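# Bent grids and weak ε-nets: the plane needs more than (1/ε) log(1/ε) points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct planar point sets for which every weak ε-net for convex sets has Ω(ε⁻¹(log(1/ε)/log log(1/ε))⁴) points. This shows that the planar lower bound Ω(ε⁻¹ log(1/ε)) of Bukh, Matoušek and Nivasch, unimproved since 2009, is not tight. The construction projects a high-dimensional grid to the plane and bends its lines into parabolas, each direction at its own scale. By a separate argument we prove a lower bound of Ω(ε⁻²) in ℝ⁴, and we raise the best known exponent in ℝᵈ from √(d/2)+O(1) to √(2d)−O(1).

## 1. Introduction

Let $P\subset\mathbb R^d$ be finite. A *weak ε-net* for $P$ is a set $N\subset\mathbb R^d$ that meets every convex set containing at least $\varepsilon|P|$ points of $P$. Let $f_d(\varepsilon)$ be the least integer such that every finite $P\subset\mathbb R^d$ has a weak ε-net of at most that size. Alon, Bárány, Füredi and Kleitman [3] proved that $f_d(\varepsilon)$ is finite. Alon, Kalai, Matoušek and Meshulam [4] called estimating it "one of the truly important open problems in combinatorial geometry".

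### Previous results

The best upper bounds are due to Rubin [12, 13]. They are $f_2(\varepsilon)=O(\varepsilon^{-3/2-\gamma})$ for every $\gamma>0$, and roughly $\varepsilon^{-(d-1/2)}$ for $d\ge3$.

Bukh, Matoušek and Nivasch [6] proved that $f_d(\varepsilon)=\Omega(\varepsilon^{-1}\log^{d-1}(1/\varepsilon))$. For $d\ge3$, Bhore, Browne and Zheng [5] recently improved this to
$$f_d(\varepsilon)=\Omega_d(\varepsilon^{-\gamma_d}),\qquad \gamma_d=\frac12\Big\lfloor\frac{\sqrt{8d+25}-1}{2}\Big\rfloor=\sqrt{d/2}+O(1).$$

In the plane the record has remained $\Omega(\varepsilon^{-1}\log(1/\varepsilon))$; see [5, Table 1]. This is the size that suffices for every range space of bounded VC-dimension [8]. Hoshen and Samotij [9] recently showed that strong nets for lines require it. It has been open whether this size also suffices for weak nets for all planar convex sets.

### New results

We answer that question in the negative.

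**Theorem 1.** *Let $b\ge3$ be an integer and let $0<\varepsilon\le\frac12 b^{-72b}$. There is a finite planar set in general position for which every weak ε-net has at least $b^4/(32\varepsilon)$ points. Consequently,*
$$f_2(\varepsilon)=\Omega\left(\frac1\varepsilon\Big(\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}\Big)^{4}\right).$$

The hulls of the subsets of $P$ with at least $\varepsilon|P|$ points have fractional piercing number $\tau^*\le1/\varepsilon$. So Theorem 1 also shows that the piercing number of a finite family of planar convex sets need not be $O(\tau^*\log\tau^*)$.

Our second result improves the exponent of [5] in every dimension $d\ge4$ except $d=7$, where the two agree.

**Theorem 2.** *For every integer $r\ge2$ there is $c_r>0$ such that $f_d(\varepsilon)\ge c_r\varepsilon^{-r}$ whenever $d\ge r(r+3)/2-1$ and $0<\varepsilon\le1/(r+2)$.*

| Dimension | Previous lower bound | This paper |
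|---|---|---|
| 2 | $\varepsilon^{-1}\log(1/\varepsilon)$ [6] | $\varepsilon^{-1}\log^{4-o(1)}(1/\varepsilon)$ |
| 4 | $\varepsilon^{-3/2}$ [5] | $\varepsilon^{-2}$ |
| 8 | $\varepsilon^{-2}$ [5] | $\varepsilon^{-3}$ |
| 13 | $\varepsilon^{-5/2}$ [5] | $\varepsilon^{-4}$ |
| large $d$ | exponent $\sqrt{d/2}+O(1)$ [5] | exponent $\sqrt{2d}-O(1)$ |

We do not determine the order of $f_2$. In particular, it remains open whether $f_2(\varepsilon)\le\varepsilon^{-1}\log^{C}(1/\varepsilon)$ for some constant $C$, a possibility discussed by Keller [10]. Theorem 1 forces $C\ge4$.

### The method and its sources

Our starting point is a construction of Džuklevski, Pálvölgyi, Pokrovskiy, Tóth, Valla and Verlinde [7, Section 3.3] for a one-round Maker–Breaker game. They project a high-dimensional grid generically to the plane, as in [2, 11]. They then *bend* three bundles of grid lines into thin convex polygons, so that three polygons from different bundles can meet only at a common vertex. The density Hales–Jewett theorem completes their argument.

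We develop this idea in three ways.

1. We use many directions and bend each at a different scale. Any point common to three polygons can then be removed from one of them by deleting a single vertex.
2. Since we may delete vertices, double counting replaces the density Hales–Jewett theorem and its weak quantitative bounds.
3. We find a quadratic bending map that produces $b^4$ scales on a grid of dimension only $6b+1$.

Sections 2–4 prove Theorem 1. Section 5 proves Theorem 2, using a quadratic lift of the kind in [5] together with a continuous form of the deletion argument.

## 2. Cores

For a finite set $S\subset\mathbb R^2$, define
$$\operatorname{core}S=\bigcap_{p\in S}\operatorname{conv}(S\setminus\{p\}).$$
A point outside the core can be removed from the hull by deleting one suitable point of $S$.

**Lemma 3.** *Let $\mathcal S$ be a finite family of $k$-point sets in the plane. Suppose that every point of the plane lies in $\operatorname{conv}S$ for at most $k$ members $S$, and in $\operatorname{core}S$ for at most two members. If $N\subset\mathbb R^2$ and $|N|<|\mathcal S|/4$, then some $S\in\mathcal S$ has a subset $T$ with $|T|\ge k/2$ and $N\cap\operatorname{conv}T=\emptyset$.*

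*Proof.* At most $2|N|$ members have a point of $N$ in their core. There are at most $k|N|$ pairs $(q,S)$ with $q\in N\cap\operatorname{conv}S$, so at most $2|N|$ members have more than $k/2$ points of $N$ in their hull. Since $4|N|<|\mathcal S|$, some member $S$ is of neither kind.

For each $q\in N\cap\operatorname{conv}S$, choose $p_q\in S$ with $q\notin\operatorname{conv}(S\setminus\{p_q\})$. Deleting all the points $p_q$ from $S$ leaves the required set $T$. ∎

## 3. Projecting and bending a grid

Fix integers $k\ge3$, $D\ge1$ and $M>k^2$, and let
$$G=\{0,\dots,k-1\}\times\{0,\dots,M-1\}^D\subset\mathbb R^{D+1}.$$
Let $V\subset\{1\}\times\{0,\dots,k-1\}^D$ be a set of exactly $k$ vectors, called *directions*, with the following two properties.

* **(V1)** The difference of any two distinct members of $V$ has a coordinate equal to $\pm1$.
* **(V2)** No three members of $V$, viewed as points, are collinear.

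A *progression* is a set
$$\ell(z,v)=\{z+tv:\ t=0,\dots,k-1\},\qquad v\in V,\quad z\in\{0\}\times\{0,\dots,M-k^2-1\}^D.$$
There are exactly $k(M-k^2)^D$ progressions, and all of them lie in $G$. Distinct progressions with the same direction are disjoint.

### 3.1 Generic projection

**Lemma 4.** *For a dense set of linear maps $A:\mathbb R^{D+1}\to\mathbb R^2$, the following hold.*

1. *$A$ is injective on $G$.*
2. *If $\ell$ is a progression and $s\in G\setminus\ell$, then $As$ is not on the line spanned by $A\ell$. In particular, distinct progressions with the same direction are mapped into distinct parallel lines.*
3. *If the segments $\operatorname{conv}A\ell_i$ of three distinct progressions $\ell_1,\ell_2,\ell_3$ have a common point, then $\ell_1\cap\ell_2\cap\ell_3\ne\emptyset$.*

*Proof.* We impose finitely many conditions, each of which fails only on a proper algebraic set of maps. First we require:

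* $A(s-s')\ne0$ for distinct $s,s'\in G$;
* $\det(Av,Aw)\ne0$ for distinct $v,w\in V$;
* $\det(Av,A(s-z))\ne0$ for every progression $\ell(z,v)$ and every $s\in G\setminus\ell(z,v)$.

In the last condition, $v$ and $s-z$ are linearly independent. Indeed, if $s-z=tv$, then $t$ is the first coordinate of $s$, which would give $s\in\ell(z,v)$. These conditions imply assertions 1 and 2.

Next take three progressions $\ell(z_i,v_i)$ with distinct directions. Let $\Delta(A)$ be the determinant of the $3\times3$ coefficient matrix of the affine functions
$$p\mapsto\det(Av_i,\ p-Az_i),\qquad i=1,2,3.$$
It is a polynomial in $A$, and it vanishes whenever the three projected lines are concurrent. For each triple for which $\Delta$ is not the zero polynomial, we require $\Delta(A)\neq0$.

Now suppose that the three segments in assertion 3 have a common point. Their directions are distinct by assertion 2, so their $\Delta$ is the zero polynomial. Evaluate it at the map $z\mapsto(t(z),\varphi(z))$, where $t(z)$ is the first coordinate of $z$ and $\varphi$ is an arbitrary linear form. This gives
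$$\varphi(z_2-z_1)\,\varphi(v_3-v_1)=\varphi(z_3-z_1)\,\varphi(v_2-v_1)\quad\text{for all }\varphi. \tag{1}$$

By (V2), the vectors $v_2-v_1$ and $v_3-v_1$ are linearly independent. So the forms that do not vanish on $v_3-v_1$ are dense among those that vanish on $v_2-v_1$. By (1), all such forms vanish on $z_2-z_1$. Hence $z_2-z_1=-\tau(v_2-v_1)$ for some real $\tau$. Substituting into (1) gives $z_3-z_1=-\tau(v_3-v_1)$.

Thus the point $s=z_i+\tau v_i$ does not depend on $i$, and $\tau$ is an integer by (V1). The projected lines are pairwise nonparallel, so their common point is $As$. That point lies on the segments, so $0\le\tau\le k-1$. Therefore $s$ belongs to all three progressions. ∎

### 3.2 Strips at separated scales

Fix a map $Q=(Q_1,Q_2):\mathbb R^{D+1}\to\mathbb R^2$ whose components are quadratic forms. Given a list of real slopes $\mu=(\mu_v)_{v\in V}$, put
$$h_v=Q_2(v)-\mu_vQ_1(v).$$
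Call $\mu$ *separated* if all $h_v$ are nonzero and, for all distinct $v,w\in V$,
$$\tfrac12<|\mu_v-\mu_w|<k,\qquad \max(|h_v|,|h_w|)>4k^3\min(|h_v|,|h_w|).$$
This is an open condition on $\mu$. Define the strips
$$W_v(\mu)=\{(x,y):\ y-\mu_vx=c\,h_v\text{ for some }c\in[1,k^2]\}.$$

**Lemma 5.** *If $\mu$ is separated, then no point lies in three of the strips $W_v(\mu)$.*

*Proof.* Suppose that $(x,y)$ lies in three strips. Label them $1,2,3$ so that $|h_3|$ is largest. Then $|h_1|,|h_2|<|h_3|/(4k^3)$.

The numbers $\lambda_i=y-\mu_ix$ satisfy $|h_i|\le|\lambda_i|\le k^2|h_i|$, and
$$(\mu_2-\mu_3)\lambda_1+(\mu_3-\mu_1)\lambda_2+(\mu_1-\mu_2)\lambda_3=0.$$
Therefore
$$\tfrac12|h_3|<|\mu_1-\mu_2|\,|\lambda_3|\le k^3(|h_1|+|h_2|)<\tfrac12|h_3|,$$
a contradiction. ∎

### 3.3 Bending

**Proposition 6.** *Suppose there is a linear map $A:\mathbb R^{D+1}\to\mathbb R^2$ such that the vectors $Av$, $v\in V$, have nonzero first coordinates and their slopes form a separated list. Then there is an injective map $\Phi:G\to\mathbb R^2$, with image in general position, such that:*

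* **(a)** *distinct progressions with the same direction have disjoint hulls $\operatorname{conv}\Phi(\ell)$;*
* **(b)** *no point lies in $\operatorname{core}\Phi(\ell)$ for three distinct progressions $\ell$.*

*Proof.* We use the following stability fact twice. If finitely many compact sets have empty intersection, then so do sufficiently small neighbourhoods of them.

The hypothesis on $A$ is open, so we may assume that $A$ also satisfies Lemma 4. For $\eta>0$, put
$$\Phi(z)=Az+\eta Q(z).$$
As $\eta\to0$, each hull $\operatorname{conv}\Phi(\ell)$ tends to the segment $\operatorname{conv}A\ell$. By Lemma 4 and stability, for all sufficiently small $\eta$ the map $\Phi$ is injective on $G$, property (a) holds, and
$$\text{if three hulls }\operatorname{conv}\Phi(\ell_i)\text{ have a common point, then }\ell_1\cap\ell_2\cap\ell_3\neq\emptyset. \tag{2}$$

Let $B$ be the symmetric bilinear map with $B(z,z)=Q(z)$. For $s\in G$, $v\in V$ and real $\tau$, we have the exact identity
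$$\Phi(s+\tau v)=\Phi(s)+\tau\,w_{s,v}+\tau^2\eta\,Q(v),\qquad w_{s,v}=Av+2\eta B(s,v). \tag{3}$$
Let $\mu^s$ be the list of slopes of the vectors $w_{s,v}$, $v\in V$. Since $G$ is finite and separation is an open condition, we may fix $\eta$ so small that $\mu^s$ is also separated for every $s\in G$.

Let $\ell$ be a progression with direction $v$, let $s\in\ell$, and let $q\in\operatorname{core}\Phi(\ell)$. Then $q\in\operatorname{conv}\Phi(\ell\setminus\{s\})$. So $q$ is a convex combination of points $\Phi(s+\tau v)$ with $1\le|\tau|<k$. By (3),
$$\frac{q-\Phi(s)}{\eta}=a\,w_{s,v}+c\,Q(v)\qquad\text{for some }a\in\mathbb R,\ c\in[1,k^2].$$
The linear form $(x,y)\mapsto y-\mu^s_vx$ vanishes on $w_{s,v}$. It follows that
$$\frac{q-\Phi(s)}{\eta}\in W_v(\mu^s). \tag{4}$$

Suppose that $q$ lies in the cores of three distinct progressions. By (2) these progressions share a point $s$, so their directions are distinct. Then (4) contradicts Lemma 5. This proves (b).

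Finally, injectivity, (a) and (b) all say that certain finite collections of hulls of subsets of $\Phi(G)$ have empty intersection. By stability, they survive a sufficiently small perturbation of $\Phi(G)$ into general position. ∎

## 4. Many scales in few dimensions

It remains to satisfy the hypothesis of Proposition 6 with $k$ much larger than $D$. The number $h_v$ equals $\det(Av,Q(v))$ divided by the first coordinate of $Av$. We arrange for it to be a product of three linear forms in $v$ divided by a fourth. Each form controls one digit of the scale of $h_v$.

Let $b\ge3$ and put
$$k=b^4,\qquad D=6b,\qquad\theta=\frac1{5k^3}.$$
Let $e_0,\dots,e_{b-1}$ be the standard basis of $\mathbb R^b$. For an integer $j$, let $L_j$ be the linear form on $\mathbb R^b$ with $L_j(e_i)=\theta^{ij}$.

Write the points of $\mathbb R^{D+1}$ as
$$z=(t;\ u_0,u_1,u_2,u_3;\ u_0',u_3'),$$
with $t\in\mathbb R$ and six blocks in $\mathbb R^b$. Define
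$$Az=\Big(L_{-b^3}(u_3),\ \ L_{-b^3}(u_3')-\tfrac14L_{b^2}(u_2)\Big),$$
$$Q(z)=\Big(L_1(u_0)\,L_b(u_1),\ \ L_1(u_0')\,L_b(u_1)\Big).$$

For $m\in\{0,\dots,k-1\}$ with base-$b$ expansion $m=m_0+m_1b+m_2b^2+m_3b^3$, let
$$v_m=(1;\ e_{m_0},e_{m_1},e_{m_2},e_{m_3};\ m\,e_{m_0},\ m\,e_{m_3}).$$
Put $V=\{v_0,\dots,v_{k-1}\}$.

**Lemma 7.** *The set $V$ satisfies (V1) and (V2), and $A$ and $Q$ satisfy the hypothesis of Proposition 6.*

*Proof.* All entries of $v_m$ lie in $\{0,\dots,k-1\}$. The projections of the $v_m$ to the blocks $(u_0,u_1,u_2,u_3)$ are distinct 0/1 vectors. This gives (V1). It also gives (V2), because no three vertices of a cube are collinear.

Direct substitution gives
$$Av_m=\theta^{-m_3b^3}\Big(1,\ m-\tfrac14\theta^{m_2b^2+m_3b^3}\Big),\qquad Q(v_m)=\theta^{m_0+m_1b}\,(1,m).$$
So the slope of $Av_m$ is
$$\mu_m=m-\tfrac14\theta^{m_2b^2+m_3b^3}\in[m-\tfrac14,\,m].$$
Any two slopes differ by at least $3/4$ and by less than $k$. Moreover,
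$$h_{v_m}=\theta^{m_0+m_1b}(m-\mu_m)=\tfrac14\theta^{m}.$$
These numbers are positive, and any two of them differ by a factor of at least $5k^3$. ∎

**Proof of Theorem 1.** Let $M=\lfloor(2\varepsilon)^{-1/D}\rfloor$. The assumption on $\varepsilon$ gives $M\ge b^{12}=k^3$. Since $b\ge3$, we have $k\ge 2D$, and hence $M\ge2Dk^2$.

Take $\Phi$ from Proposition 6 and let $P=\Phi(G)$. Then $n=|P|=kM^D$, so
$$\varepsilon n\le k/2.$$
By Bernoulli's inequality,
$$n\ge k(M+1)^D\Big(1-\frac D{M+1}\Big)\ge\frac{k}{4\varepsilon}.$$
For the same reason, the number of progressions is
$$k(M-k^2)^D\ge n\Big(1-\frac{Dk^2}{M}\Big)\ge\frac n2.$$

Let $\mathcal S$ be the family of the sets $\Phi(\ell)$. By (a), a point of the plane lies in at most one hull for each direction, and so in at most $k$ hulls. By (b), it lies in at most two cores.

If $|N|<n/8$, Lemma 3 therefore gives a convex set that misses $N$ and contains at least $k/2\ge\varepsilon n$ points of $P$. Hence every weak ε-net for $P$ has at least
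$$\frac n8\ge\frac{k}{32\varepsilon}=\frac{b^4}{32\varepsilon}$$
points.

For the asymptotic statement, let $\varepsilon$ be small and take
$$b=\Big\lfloor\frac{\ln(1/(2\varepsilon))}{72\ln\ln(1/\varepsilon)}\Big\rfloor.$$
Then $3\le b\le\ln(1/\varepsilon)$, and so $b^{72b}\le1/(2\varepsilon)$. ∎

## 5. Higher dimensions

Bhore, Browne and Zheng [5] apply quadratic lifts to integer grids with many exact point–hyperplane incidences. For $r=2$, the map below is their lift $(x,y,x^2,xy)$. We apply it to a continuous measure and to thin slabs, which avoids the loss caused by requiring exact incidences. Afshani [1] used lifted slabs earlier, for lower bounds in range searching.

As in Lemma 3, we avoid each net point by deleting a small part of a heavy set. The key fact is that a net point affecting many slabs is cheap to avoid.

Fix $r\ge2$. For $x\in\mathbb R^{r-1}$, write $\hat x=(1,x)\in\mathbb R^r$ as a column vector. On the box $R=[0,1]^{r-1}\times[-1,r+1]$, define
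$$\Psi(x,y)=(\hat x\hat x^{\mathsf T},\ y\hat x).$$
This map is continuous and injective. It takes values in the affine space of pairs $(\Sigma,c)$, where $c\in\mathbb R^r$ and $\Sigma$ is a symmetric $r\times r$ matrix with upper left entry 1. That space has dimension $d_r=r(r+3)/2-1$, and we identify it with $\mathbb R^{d_r}$.

Fix $0<\delta\le1$. For $a\in[0,1]^r$, define the slab
$$F_a=\{(x,y):\ x\in[0,1]^{r-1},\ |y-a\cdot\hat x|\le\delta\}\subset R.$$
Let $\kappa_j$ be the volume of the unit ball in $\mathbb R^j$, and put $C_r=2^r\kappa_r\kappa_{r-1}(r-1)^{(r-1)/2}$.

**Lemma 8.** *For every $q\in\mathbb R^{d_r}$ there are closed sets $U_q\subset\mathbb R^r$ and $E_q\subset\mathbb R^{r-1}$ with*
$$\operatorname{vol}_r(U_q)\cdot\operatorname{vol}_{r-1}(E_q)\le C_r\delta^r$$
*and the following property. Whenever $a\in[0,1]^r$, $T\subset F_a$ and $q\in\operatorname{conv}\Psi(T)$, we have $a\in U_q$, and $T$ contains a point $(x,y)$ with $x\in E_q$.*

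*Proof.* Write $q=(\Sigma,c)$. If $q$ lies in none of the sets $\operatorname{conv}\Psi(F_a)$, take $U_q$ and $E_q$ empty. Otherwise fix $a_0$ with $q\in\operatorname{conv}\Psi(F_{a_0})$.

Whenever $T\subset F_a$ and $q\in\operatorname{conv}\Psi(T)$, there is a finitely supported random point $(x,y)\in T$ with
$$\Sigma=\mathbb E[\hat x\hat x^{\mathsf T}],\qquad c=\mathbb E[y\hat x]. \tag{5}$$
In particular, $\Sigma$ is positive semidefinite.

*Case 1: $\Sigma$ is singular.* Fix $u\ne0$ with $\Sigma u=0$. In every representation (5) we have $\mathbb E(u\cdot\hat x)^2=0$. So we may take $U_q=[0,1]^r$ and $E_q=\{x:u\cdot\hat x=0\}$, which has volume zero.

*Case 2: $\Sigma$ is positive definite.* By (5) and the Cauchy–Schwarz inequality, every $u\in\mathbb R^r$ satisfies
$$|u\cdot(c-\Sigma a)|=\big|\mathbb E[(y-a\cdot\hat x)(u\cdot\hat x)]\big|\le\delta\,(u^{\mathsf T}\Sigma u)^{1/2}.$$
The same bound holds with $a_0$ in place of $a$. Taking $u=a-a_0$ and subtracting gives $u^{\mathsf T}\Sigma u\le2\delta(u^{\mathsf T}\Sigma u)^{1/2}$. Thus $a$ lies in the ellipsoid
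$$U_q=\{a:\ (a-a_0)^{\mathsf T}\Sigma(a-a_0)\le4\delta^2\},$$
whose volume is $\kappa_r(2\delta)^r(\det\Sigma)^{-1/2}$.

Now write
$$\Sigma=\begin{pmatrix}1&m^{\mathsf T}\\ m&\Gamma+mm^{\mathsf T}\end{pmatrix}.$$
The Schur complement $\Gamma$ is positive definite, and $\det\Gamma=\det\Sigma$. In every representation (5), the random vector $x$ has mean $m$ and covariance matrix $\Gamma$. Hence
$$\mathbb E[(x-m)^{\mathsf T}\Gamma^{-1}(x-m)]=r-1.$$
Some value of $x$ therefore lies in the ellipsoid
$$E_q=\{x:\ (x-m)^{\mathsf T}\Gamma^{-1}(x-m)\le r-1\},$$
whose volume is $\kappa_{r-1}(r-1)^{(r-1)/2}(\det\Sigma)^{1/2}$. The determinants cancel in the product of the two volumes, which equals $C_r\delta^r$. ∎

**Proof of Theorem 2.** Since $f_d$ is nondecreasing in $d$, we may assume that $d=d_r$. Put $\delta=(r+2)\varepsilon\le1$. Let $\nu$ be the image under $\Psi$ of the uniform probability measure on $R$.

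*Claim. If $|N|<1/(2C_r\delta^r)$, then some compact convex set $K$ with $\nu(K)>\varepsilon$ misses $N$.*

By Lemma 8,
$$\int_{[0,1]^r}\ \sum_{q\in N:\ a\in U_q}\operatorname{vol}_{r-1}(E_q)\ da\le|N|\,C_r\delta^r<\frac12.$$
Choose $a$ for which the integrand is less than $1/2$. Then choose a compact set $X\subset[0,1]^{r-1}$ of volume greater than $1/2$ that avoids every $E_q$ with $q\in N$ and $a\in U_q$.

Let $T=\{(x,y)\in F_a:x\in X\}$ and $K=\operatorname{conv}\Psi(T)$. The set $K$ is compact, and it misses $N$ by Lemma 8. Also
$$\nu(K)\ge\frac{2\delta\,\operatorname{vol}_{r-1}(X)}{r+2}>\varepsilon.$$
This proves the claim.

It remains to pass to finite sets. Suppose that $f=f_d(\varepsilon)<1/(2C_r\delta^r)$. Divide each side of $R$ into $j$ equal parts, and let $P_j$ be the image under $\Psi$ of the centres of the resulting $j^r$ boxes. The uniform measures on $P_j$ converge weakly to $\nu$.

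Each $P_j$ has a weak ε-net $N_j$ with at most $f$ points. Points outside $\operatorname{conv}P_j$ can be discarded, so we may assume that $N_j$ lies in the compact set $\operatorname{conv}\Psi(R)$. List each $N_j$ as an $f$-tuple, with repetitions if needed. Pass to a subsequence along which these tuples converge, and let $N$ be the set of entries of the limit.

Take $K$ from the claim, and let $K'$ be an open convex neighbourhood of $K$ whose closure misses $N$. For large $j$ in the subsequence, $K'$ misses $N_j$. By weak convergence, it also contains more than $\varepsilon|P_j|$ points of $P_j$. This is a contradiction. Hence
$$f_d(\varepsilon)\ge\frac{\varepsilon^{-r}}{2C_r(r+2)^r}.\qquad∎$$
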